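\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{remark}[prop]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Es{\E_\star}\def\Ps{\P_\star}
\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cI{\mathcal I}
\def\hR{\widehat R}\def\ep{\epsilon}\def\La{\Lambda}\def\err{\mathsf{err}}
\def\ad{\alpha_{\rm d}}\def\Var{{\rm Var}}

\begin{document}
\title[Sampling for the binary perceptron]{Sampling for the symmetric binary perceptron:\\ Reaching the dynamical threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sample in polynomial time, to any inverse polynomial accuracy in total variation, from the Gibbs measure of the symmetric binary perceptron with a smooth positive activation. This holds at every constraint density below the predicted dynamical transition. The sampler inserts the constraints one by one and runs Glauber dynamics in between. Its analysis applies the cavity method to the slow modes of the dynamics. For suitable activations concentrated on $[-\kappa,\kappa]$, the densities covered reach the order $\kappa^2\log(1/\kappa)$.
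\end{abstract}
\maketitle

\section{Introduction}

Mean-field models of glasses are predicted to undergo a dynamical transition, at which local Markov chains cease to equilibrate (see \cite{KT,BCKM}). Sampling is expected to be easy up to that point. We confirm this for the symmetric binary perceptron of \cite{APZ} with a soft activation. Specifically, fix $\alpha>0$, set $M=\lfloor\alpha N\rfloor$, and let $G=(g_{ai})$ be an $M\times N$ matrix of independent uniform signs. For $m\le M$ consider the probability measure
\begin{equation}\label{gibbs}
\mu_m(x)\propto\prod_{a=1}^m\psi(S_a(x)),\qquad S_a(x)=\frac1{\sqrt N}\sum_i g_{ai}x_i,\qquad x\in\{\pm1\}^N .
\end{equation}
Throughout, the activation $\psi$ is even, smooth and bounded away from zero, and $\psi$ and each of its derivatives are bounded. We normalize it by $\E\psi(\xi)=1$, where $\xi$ denotes a standard normal variable.

For the hard activation $\mathbf 1_{[-\kappa,\kappa]}$, typical solutions are isolated \cite{PX,ALS}, and stable algorithms cannot sample them at any density \cite{EG}. Softening the walls changes the picture. The dynamical transition of the binary perceptron at positive temperature was studied by Horner \cite{Ho}, and a non-rigorous analysis of diffusion samplers for reweighted perceptrons is given in \cite{DSBL}. On the rigorous side, \cite{AJKPV} proves rapid mixing for Hamiltonians with a uniformly small Hessian. We are not aware of a proven sampler for \eqref{gibbs} beyond such perturbative regimes.

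More is known for other models. The Sherrington--Kirkpatrick model, whose transition is continuous, can now be sampled throughout its high temperature phase \cite{DHMR,HLY,LSS,OAI}. For $p$-spin models the samplers of \cite{EMS,HMP,HMRW} rely on stochastic localization. When the transition is discontinuous, that method stops strictly short of it (see \cite{GDKZ}). For colourings of sparse random graphs, where neighbourhoods are trees, the reconstruction threshold was recently reached in \cite{GZ}.

To define the threshold for \eqref{gibbs}, put $\Psi_q(z)=\E\psi(z+\sqrt{1-q}\,\xi)$ and
\begin{equation}\label{SE}
\cI(q)=\E\,\frac{\Psi_q'(\sqrt q\,\xi)^2}{\Psi_q(\sqrt q\,\xi)},\qquad \phi(r)=\E\tanh^2(r+\sqrt r\,\xi).
\end{equation}
Both functions are continuous and non-decreasing (by Jensen's inequality), and both vanish at zero. The usual criterion places the dynamical transition at the first appearance of a positive fixed point, namely at
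\begin{equation}\label{ad}
\ad=\sup\big\{\alpha:\ \phi(\alpha\,\cI(q))<q\ \text{ for all } q\in(0,1]\big\}.
\end{equation}

By Glauber dynamics we mean that each spin is resampled from its conditional law at rate one. Our sampler has a single parameter $t$. It starts from a uniform $x$ and then performs the following stage for $m=0,\dots,M-1$.
\begin{quote}
\emph{Stage $m$.} With probability $\psi(S_{m+1}(x))/\|\psi\|_\infty$, keep $x$ and end the stage. Otherwise, run Glauber dynamics for $\mu_m$ from $x$ for time $t$, and try again.
\end{quote}
Since $\inf\psi>0$, it makes $O(N^2t)$ single spin updates on average. Sampling by successive insertion of constraints is familiar from sparse models \cite{Ef,GZ}.

\begin{theo}\label{thm-sample}
Let $\alpha<\ad$. For any $D$ there exists $C$ such that, with probability tending to one over $G$, the output of the sampler with $t=N^C$ has a law within total variation distance $N^{-D}$ of $\mu_M$.
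\end{theo}

Our second result concerns the stationary Glauber dynamics $(X_t)$ for $\mu_M$ and its semigroup $P_t$. We write $x_B=\prod_{i\in B}x_i$.

\begin{theo}\label{thm-relax}
Let $\alpha<\ad$. For any $\ep>0$, $k$ and $D$ there exist $T$ and $C$ such that, with probability tending to one over $G$,
\[
\P\big(|\langle X_0,X_T\rangle|>\ep N\,\big|\,G\big)\le N^{-D},\qquad
\max_{|B|\le k}\Var_{\mu_M}(P_{N^C}\,x_B)\le N^{-D}.
\]
\end{theo}

\begin{remark}\label{rem-KS}
As $\Psi_q'$ is odd, $\cI(q)=\lambda^2q+o(q)$ with $\lambda=\E\psi''(\xi)$. Also $\phi(r)=r+o(r)$. Hence $\ad>0$, and $\alpha<\ad$ implies $\alpha\lambda^2<1$. Condition \eqref{ad} asks that $\phi^{-1}(q)-\alpha\cI(q)$ be \emph{positive}. Uniqueness of the fixed point along stochastic localization would ask that it be \emph{increasing}.
\end{remark}

\begin{remark}
We do not prove that the dynamics is slow for $\alpha>\ad$, so the sharpness of \eqref{ad} remains a prediction. Activations that vanish somewhere are not covered, and we make no claim about mixing from the worst initial state.
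\end{remark}

The proofs measure the slow part of an observable by a resolvent, whose variational formula involves only the Gibbs measure and the Dirichlet form. Removing a few spins or constraints therefore passes slow modes to a smaller system, at a bounded cost in time. Finitely many such steps drive the autocorrelation close to zero, and $O(\log N)$ further steps give polynomial accuracy. The static cavity method for perceptrons is developed in \cite[Chapter 2]{Ta}. Related uses of slow modes appear in \cite{MS,LMRRW}. We also need self-averaging of the dynamics on bounded time intervals. For Langevin dynamics this was obtained from Lipschitz estimates in \cite{BDG}, and it was extended in \cite{DS} to initial states that depend on the disorder, by passing to a conditional law of the latter. Lemma \ref{lem-self} follows that scheme.

In Section \ref{sec-margin} we estimate $\ad$ for narrow activations. Section \ref{sec-main} reduces both theorems to Propositions \ref{prop-macro} and \ref{prop-micro}. Section \ref{sec-tools} contains the self-averaging and cavity estimates, from which these propositions are derived in Sections \ref{sec-macro} and \ref{sec-micro}.

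\section{Small margins: the size of the threshold}\label{sec-margin}

For small $\kappa$, the online algorithm of \cite{BS} solves the constraints $|S_a(x)|\le\kappa$ at densities of order $\kappa^2$. Stable algorithms fail to do so above a constant multiple of $\kappa^2\log(1/\kappa)$, by \cite{GKPX}. Our sampler works at densities of the latter order, while violating an arbitrarily small fraction of the constraints.

\begin{prop}
Fix $c<4/\pi^2$. For all small enough $\kappa$ and any $\omega\in(0,1)$, there is an activation equal to $\omega$ outside $[-\kappa,\kappa]$ with $\ad\ge c\kappa^2\log(1/\kappa)$. For $\alpha<\ad$, a sample from the corresponding $\mu_M$ violates at most $2\omega M$ constraints with probability tending to one.
\end{prop}

\begin{proof}
Choose an even $v\in C_c^\infty(-1,1)$ with $\int v^2=1$ such that $I=4\int (v')^2$ satisfies $cI<4$. This is possible because the infimum of $I$ is $\pi^2$. Let $\psi_0$ be the normalized multiple of $v(z/\kappa)^2$, and let $\psi=(1-\omega)\psi_0+\omega$. As $\cI$ is convex in the activation and vanishes for constants, it suffices to bound $\cI$ for $\psi_0$.

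For $\psi_0$ we have $\cI(q)\le\cI(1)\le e^{\kappa^2/2}I/\kappa^2$. If $1-q\ge\kappa^2$, then $(\log\Psi_q)''\in[-(1-q)^{-1},0]$, so $|(\log\Psi_q)'(z)|\le|z|/(1-q)$. Since $\E[q\xi^2\Psi_q(\sqrt q\xi)]\le q(1-q)+q^2\kappa^2$, this gives $\cI(q)\le2q/(1-q)$. Moreover,
\[
1-\phi(r)=e^{-r/2}\,\E\,{\rm sech}(\sqrt r\xi)\ge e^{-r/2}(1+r)^{-1/2}\ge e^{-r}.
\]
Take $\alpha=c\kappa^2\log(1/\kappa)$. The function $y\log(1/y)/(1-y)$ is increasing and exceeds $2\alpha$ at $y=\kappa^2$. So for $q>0$ with $1-q\ge\kappa^2$ we have $\alpha\cI(q)<\log\frac1{1-q}$, whence $\phi(\alpha\cI(q))<q$. For $1-q<\kappa^2$ we have $1-\phi(\alpha\cI(q))\ge\kappa^{cI/2+o(1)}>\kappa^2$.

Under the law $\Ps$ of Section \ref{sec-main}, the constraints are violated independently, each with probability at most $\omega+o(1)$. The last claim thus follows from Proposition \ref{prop-static}(b) and \eqref{transfer}.
\end{proof}

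\section{Proof of Theorems \ref{thm-sample} and \ref{thm-relax}}\label{sec-main}

Fix $\alpha<\ad$. We need the systems built from the upper left $m\times n$ block of $G$. For $x\in\{\pm1\}^n$ define $S_a(x)$ as in \eqref{gibbs}. With $\varepsilon_i$ independent uniform signs, let
\[
\psi_n(z)=\frac{\E\psi(z+N^{-1/2}\sum_{i=n+1}^N\varepsilon_i)}{\E\psi(N^{-1/2}\sum_{i=1}^N\varepsilon_i)},\qquad
Z_{m,n}=2^{-n}\sum_x\prod_{a\le m}\psi_n(S_a(x)),
\]
and let $\mu=\mu_{m,n}$ be the associated Gibbs measure. Then $\mu_{m,N}=\mu_m$ and $\E Z_{m,n}=1$. The \emph{planted} law of the block is $d\Ps=Z_{m,n}\,d\P$, so for $Y\ge0$,
\begin{equation}\label{transfer}
\E[Y;\,Z_{m,n}\ge1/N]\le N\,\Es Y .
\end{equation}
Let $(X_t)$ be the stationary Glauber dynamics for $\mu$, and let $X_\infty$ be an independent sample from $\mu$. Under $\Ps$ the point $X_0$ is uniform. Given $X_0$, the rows are independent, with densities $\psi_n(S_a(X_0))$.

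Hereafter $(m,n)$ is any sequence with $m\le M$ and $n/N\to1$, and $N$ is large. Estimates valid along all such sequences hold uniformly over $m\le M$ and $n\ge N-\sqrt N$. We call a quantity \emph{negligible} if it is $O(N^{-D})$ for every $D$.

Let $L$ be the generator of the dynamics. Its Dirichlet form is
\begin{equation}\label{dir}
\cE(f)=\sum_{\{x,y\}:\,x\sim y}\frac{\mu(x)\mu(y)}{\mu(x)+\mu(y)}(f(x)-f(y))^2 .
\end{equation}
The resolvent $\Pi_t=(1-tL)^{-1}$ is the average of $P_\tau$ over an exponential time $\tau$ of mean $t$. For $h^\circ=h-\mu(h)$ put
\[
\cV_t(h)=\mu(h^\circ\,\Pi_th^\circ).
\]
This is a non-negative quadratic form, and $\Var_\mu(P_th)\le\mu(h^\circ P_th^\circ)\le\cV_t(h)$. With $\eta=\psi'/\psi$, the two overlaps of interest are
\[
R(x,y)=\frac1N\sum_{i\le n}x_iy_i,\qquad \hR(x,y)=\frac1N\sum_{a\le m}\eta(S_a(x))\,\eta(S_a(y)).
\]

We use two standard facts about functions $\varphi$ with bounded derivatives. First, by Lindeberg's method, replacing the signs $g_{ai}$ by Gaussians changes $\E[\varphi_1(S_a(x))\varphi_2(S_a(y))]$ by $O(1/N)$, uniformly over $x,y\in[-1,1]^n$. Second, there is a Fourier expansion
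\begin{equation}\label{fourier}
\varphi(S_a(x))=\sum_{B\subset[n]}\widehat\varphi(B)\,g_{a,B}\,x_B,\qquad \sum_B\widehat\varphi(B)^2|B|^r\le C_r\quad(r\ge0).
\end{equation}
The bound holds because discrete derivatives of order $r$ are $O(N^{-r/2})$. Here $\widehat\varphi(B)$ depends only on $|B|$, and for odd $\varphi$ it vanishes unless $|B|$ is odd.

\begin{prop}\label{prop-macro}
For any $\ep>0$ there exists $T_0$ such that $\Ps\big(|R(X_0,X_t)|+|\hR(X_0,X_t)|>\ep\big)$ is negligible, uniformly in $t\in[T_0,\infty]$.
\end{prop}

\begin{prop}\label{prop-micro}
For any $D$ there exists $C$ such that $\Es\cV_{N^C}(x_B)\le N^{-D}$ for $n=N$, all $m\le M$ and all $|B|\le N^{1/4}$.
\end{prop}

The next proposition, which relies only on Proposition \ref{prop-macro}, links $\Ps$ to $\P$.

\begin{prop}\label{prop-static}
{\rm(a)} For some $c,\ep_0>0$, the overlap $R=R(X_0,X_\infty)$ satisfies $\Es[e^{cNR^2};|R|\le\ep_0]\le C$.

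{\rm(b)} $\P(\min_{m\le M}Z_{m,N}<1/N)\to0$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm-sample} and \ref{thm-relax}]
Theorem \ref{thm-relax} follows from the three propositions, \eqref{transfer} and Markov's inequality.

For Theorem \ref{thm-sample}, let $\mathsf K$ be the Markov kernel of stage $m$. Put $p=\psi(S_{m+1})/\|\psi\|_\infty$ and $\bar p=\mu_m(p)$, noting that $\bar p$ is bounded away from zero. Conditioning on the first attempt and using reversibility,
\[
\mu_m\mathsf K=p\,\mu_m+(1-\bar p)\,\mu_m\mathsf K-\big((P_tp-\bar p)\mu_m\big)\mathsf K .
\]
As $p\,\mu_m=\bar p\,\mu_{m+1}$, we get $\|\mu_m\mathsf K-\mu_{m+1}\|_{\rm TV}\le C\delta_m$, where $\delta_m^2=\cV_t(\psi(S_{m+1}))$ is computed for $\mu_m$. Markov kernels contract total variation, so the final error is at most $C\sum_m\delta_m$. Row $m+1$ is independent of $\mu_m$. Hence, by \eqref{transfer} and \eqref{fourier},
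\[
\E[\delta_m^2;\,Z_{m,N}\ge1/N]\le N\sum_B\widehat\psi(B)^2\,\Es\cV_t(x_B).
\]
The sets with $|B|>N^{1/4}$ have negligible total weight by \eqref{fourier}, and Proposition \ref{prop-micro} covers the rest. So the right side is below any given power of $N$ when $t=N^C$ with $C$ large. We conclude by Proposition \ref{prop-static}(b).
\end{proof}

\subsection{Proof of Proposition \ref{prop-static}}
By Lindeberg's method and the Hermite expansion of $\psi$,
\begin{equation}\label{Gam}
\Gamma(x,y):=\E[\psi_n(S_1(x))\psi_n(S_1(y))]\le1+\tfrac12\lambda^2R^2+CR^4+C/N,\qquad R=R(x,y).
\end{equation}
(a) Let $Z(u)$ be the contribution to $Z_{m,n}$ from those $y$ with $u\le|R(X_0,y)|\le\ep_0$. Then $\Es Z(u)$ is the average of $\Gamma^m\mathbf 1\{u\le|R|\le\ep_0\}$ over uniform $x,y$. For such $x,y$ the overlap is sub-Gaussian with variance proxy $1/N$. As $\alpha\lambda^2<1$, for small $\ep_0$ we get $\Es Z(u)\le Ce^{-c'Nu^2}$. Further, $\Ps(Z_{m,n}<\delta)\le\delta$ for every $\delta$. Thus
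\[
\Ps\big(u\le|R(X_0,X_\infty)|\le\ep_0\big)\le\delta+Ce^{-c'Nu^2}/\delta,
\]
and optimizing over $\delta$ proves (a).

(b) Write $Z_m=Z_{m,N}$. Given the first $m$ rows, $Z_{m+1}/Z_m$ is bounded above and below and has mean one. By \eqref{Gam} its variance is at most $Cv_m/N$, where $v_m=1+N\mu_m^{\otimes2}(R^2)$. The function $\Phi(z)=\log(1+1/z)$ has $\Phi''(z)\le z^{-2}$, so the conditional mean of $\Phi(Z_{m+1})-\Phi(Z_m)$ is at most $Cv_m/N$.

Let $\tau$ be the first $m$ with $Z_m<1/N$. When $|R|\le\ep_0$ we use $cNR^2\le\Phi(Z_m)+Z_me^{cNR^2}$. Otherwise we use $NR^2\le N^2Z_m$, valid on $\{\tau>m\}$. By (a) and Proposition \ref{prop-macro},
\[
\E[v_m;\tau>m]\le C+C\,\E\Phi(Z_{m\wedge\tau}).
\]
Gronwall's lemma gives $\E\Phi(Z_{M\wedge\tau})\le C$, whence $\P(\tau\le M)\le C/\log N$. \qed

\section{Self-averaging and the cavity inequality}\label{sec-tools}

\subsection{Self-averaging}
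Let $u=\log\psi_n$ and $H=\sum_{a\le m}u(S_a)$. Write $\partial_if$ for half the difference between the values of $f$ at $x_i=1$ and at $x_i=-1$. Let $\Omega=\{\|G\|\le C_0\sqrt N\}$, with $G$ now the $m\times n$ block. Since $Z_{m,n}\le C^M$, we can fix $C_0$ so that $\Ps(\Omega^c)\le e^{-N}$.

\begin{lem}\label{lem-grad}
On $\Omega$ we have $\max_x\|\nabla^2H\|\le C$, and $\max_x|\nabla P_tf|\le e^{Ct}\max_x|\nabla f|$ for all $f$ and $t$.
\end{lem}

\begin{proof}
By Taylor expansion, for $i\ne j$,
\begin{align}
\partial_iH&=N^{-1/2}\sum_ag_{ai}u'(S_a)-x_iN^{-1}\sum_au''(S_a)+O(N^{-1/2}),\label{field}\\
\partial_i\partial_jH&=N^{-1}\sum_ag_{ai}g_{aj}u''(S_a)-N^{-3/2}\sum_a(x_ig_{aj}+x_jg_{ai})u'''(S_a)+O(N^{-1}).\nonumber
\end{align}
On $\Omega$, each of the three matrices in the second line has bounded norm, also after deleting its diagonal. This proves the first claim.

With $\theta_j=\tanh\partial_jH$ we have $Lf=\sum_j(\theta_j-x_j)\partial_jf$, and spin $j$ flips at rate $c_j=(1-x_j\theta_j)/2$. The matrix $A_{ij}=\partial_i\theta_j$ satisfies
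\[
A_{ij}=(1-\theta_j^2)\,\partial_i\partial_jH+O\big((\partial_i\partial_jH)^2\big),\qquad |A_{ij}|\le Cc_j|\partial_i\partial_jH| .
\]
So $\|A\|\le C$ and $\sum_jA_{ij}^2/c_j\le C$. Let $v=\nabla P_tf$. The rule $\partial_i(ab)=a\partial_ib+b\partial_ia-2x_i\partial_ia\,\partial_ib$ gives
\[
(\tfrac{d}{dt}-L)v_i=-v_i+(Av)_i-2x_i\sum_jA_{ij}\partial_jv_i .
\]
Consequently,
\[
(\tfrac{d}{dt}-L)|v|^2\le2\|A\||v|^2-4\sum_{i,j}\big[x_iv_iA_{ij}\partial_jv_i+c_j(\partial_jv_i)^2\big]\le C|v|^2 ,
\]
and the maximum principle completes the proof.
\end{proof}

\begin{lem}\label{lem-self}
For fixed $t$ and $\ep>0$, each of $R(X_0,X_t)$ and $\hR(X_0,X_t)$ lies within $\ep$ of its $\Ps$-mean, except with negligible probability.
\end{lem}

\begin{proof}
Condition on $X_0$, whose value is irrelevant by symmetry. Let $f$ be $\sqrt NR(X_0,\cdot)$ or $\sqrt N\hR(X_0,\cdot)$. On $\Omega$ we have $|\nabla f|\le C$, as in \eqref{field}. By Lemma \ref{lem-grad}, the martingale $P_{t-s}f(X_s)$ then has bounded jumps and bounded predictable variation. Freedman's inequality shows that $|f(X_t)-P_tf(X_0)|\le N^{0.3}$, except with negligible probability.

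Next let $G,\widetilde G\in\Omega$ differ in at most $N^{1.1}$ entries. If $d_1,d_2,\dots$ count the differences in each row, or in each column, then
\[
\sum_l\min(1,d_l/\sqrt N)^2\le\sum_l\min(1,d_l/\sqrt N)\le N^{0.6}.
\]
Hence $\|f-\widetilde f\|_\infty\le CN^{0.1}$. Applying the row bound to $u'(S_a),u''(S_a)$ and the column bound to the explicit $g_{ai}$ in \eqref{field} gives $|\theta-\widetilde\theta|\le CN^{0.3}$ at every $x$. Since $(L-\widetilde L)F=\langle\theta-\widetilde\theta,\nabla F\rangle$, Duhamel's formula and Lemma \ref{lem-grad} yield
\[
|P_tf(X_0)-\widetilde P_t\widetilde f(X_0)|\le C_tN^{0.3}.
\]
The rows of $G$ are independent and have bounded densities. So functions that are $1$-Lipschitz for the Hamming distance are sub-Gaussian with variance proxy $CN^2$. Up to a negligible event, $G$ is therefore within distance $N^{1.1}$ of any given set of probability at least $1/3$. Apply this to the parts of $\Omega$ where $P_tf(X_0)$ is at least, or at most, its median.
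\end{proof}

\subsection{Two cavities}
We compare $\mu=\mu_{m,n}$ with a smaller system $\mu'$, all of whose objects carry a prime. Let $\E_g$ be the uniform average over the removed entries of $G$.

\emph{Removing $k$ spins.} Here $\mu'=\mu_{m,n-k}$. Write configurations as $(x,\sigma)$, where $\sigma$ is indexed by the set $A$ of removed spins, and let $\E_\sigma$ be the uniform average over $\sigma$. Set
\begin{equation}\label{wspin}
\begin{aligned}
w(x,\sigma)&=\prod_{a\le m}\frac{\psi_n(S_a(x)+N^{-1/2}\sum_{i\in A}g_{ai}\sigma_i)}{\psi_{n-k}(S_a(x))}\\
&=\prod_{a\le m}\sum_{B\subset A}N^{-|B|/2}\eta_{|B|}(S_a(x))\,g_{a,B}\,\sigma_B .
\end{aligned}
\end{equation}
In this expansion $\eta_0=1$, and $\eta_l\psi_{n-k}$ is a symmetric average of translates of $\psi_n^{(l)}$ by $O(N^{-1/2})$. So the $\eta_l$ have uniformly bounded derivatives, $\eta_1$ is odd, and $\eta_1\to\eta$ uniformly. In particular,
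\begin{equation}\label{kern}
\E_g[w(x,\sigma)w(y,\widetilde\sigma)]=e^{\langle\sigma,\widetilde\sigma\rangle\hR(x,y)}+o(1).
\end{equation}

\emph{Removing $j$ rows.} Here $\mu'=\mu_{m-j,n}$ and $w(x)=\prod_a\psi_n(S_a(x))$, with the product over the removed rows. There is no variable $\sigma$.

In both cases put $W=\E_\sigma w$ and $Z=\mu'(W)$. Then $\mu$ has density $w/Z$ with respect to $\mu'\otimes{\rm uniform}$, and
\begin{equation}\label{plant}
\E_gw=1,\qquad \Es Y=\Es'\E_g[ZY].
\end{equation}
The letter $\La$ denotes a constant that may change from line to line. It may depend on $k$ when spins are removed, and it has the form $C^j$ when rows are removed. We have $\E_gw^2\le\La$ and $W\ge1/\La$. For spins, the latter follows from Jensen's inequality, since each factor in \eqref{wspin} is $1+O(N^{-1/2})$ and has $\E_\sigma$-mean one.

\begin{lem}\label{lem-cav}
Let $|h|\le\La$ and $F=\E_\sigma[h^\circ w]$. For $s,t>0$ and $T\ge1$,
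\begin{equation}\label{cav}
\Es\cV_t(h)\le\Es'\E_g\Big[\mu'\Big(\frac{(\Pi'_sF)^2}{\Pi'_TW}\Big)+\La\frac st\,\cV'_s(F)\Big]+\La\sqrt{T/t}+\La e^{-N}.
\end{equation}
\end{lem}

\begin{proof}
We first show that on $\Omega$, for any $f$ and $\bar f=\mu(f\,|\,x)$,
\begin{equation}\label{comp}
\mu((f-\bar f)^2)\le\La\,\cE(f),\qquad \cE'(\bar f)\le\La Z\,\cE(f).
\end{equation}
The edge weights in \eqref{dir} are within a factor two of $\min(\mu(x),\mu(y))$. For rows, \eqref{comp} thus follows from $Z\mu=W\mu'\ge\mu'/\La$.

For spins, let $\pi_x$ be the conditional law of $\sigma$. By Lemma \ref{lem-grad} it is within a factor $\La$ of a product measure. It therefore satisfies a Poincar\'e inequality with constant $\La$, which gives the first bound. If $y$ differs from $x$ at site $i$, then $\pi_y/\pi_x=e^{O(\delta_i)}$, where
\[
\delta_i=\sum_{l\in A}\max_\sigma|\partial_i\partial_lH(x,\sigma)|,\qquad\sum_i\delta_i^2\le\La .
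\]
Hence
\[
(\bar f(x)-\bar f(y))^2\le2\pi_y\big((f(x,\cdot)-f(y,\cdot))^2\big)+\La\delta_i^2\,\Var_{\pi_x}f(x,\cdot).
\]
Multiply by $\min(W\mu'(x),W\mu'(y))$, sum over edges, and use the first bound together with $W\ge1/\La$. This proves \eqref{comp}.

Now take $f=\Pi_th^\circ$. Then $|f|\le\La$, $t\cE(f)\le\La$ and
\[
Z\cV_t(h)=2Z\mu(fh^\circ)-Z\mu(f^2)-tZ\cE(f).
\]
Put $U=\Pi'_sF$ and $\bar W=\Pi'_TW$. By \eqref{comp} and $F=U-sL'U$,
\[
Z\mu(fh^\circ)\le\mu'(\bar fF)+\La Zt^{-1/2}=\mu'(\bar fU)+s\cE'(\bar f,U)+\La Zt^{-1/2}.
\]
The spectral theorem gives $\mu'((\varphi-\Pi'_T\varphi)^2)\le T\cE'(\varphi)$ for every $\varphi$. With $\varphi=\bar f^2$ and $\cE'(\bar f^2)\le\La Z/t$, we get
\[
Z\mu(f^2)\ge\mu'(\bar f^2W)\ge\mu'(\bar f^2\bar W)-\La\big(\mu'(W^2)ZT/t\big)^{1/2}.
\]
Finally, $tZ\cE(f)\ge t\cE'(\bar f)/\La$, and completing squares,
\[
2\mu'(\bar fU)-\mu'(\bar f^2\bar W)\le\mu'(U^2/\bar W),\qquad
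2s\cE'(\bar f,U)-\frac t\La\cE'(\bar f)\le\La\frac{s^2}t\cE'(U).
\]
Since $\mu'(F)=0$, we have $s\cE'(U)\le\cV'_s(F)$. Taking expectations as in \eqref{plant}, and using $\cV_t(h)\le\La$ off $\Omega$, yields \eqref{cav}.
\end{proof}

\section{Proof of Proposition \ref{prop-macro}}\label{sec-macro}

All powers of $R$ and $\hR$ are non-negative definite kernels. By reversibility, all moments of $R(X_0,X_t)$ and $\hR(X_0,X_t)$ are thus non-negative and non-increasing in $t\in[0,\infty]$. Let $q(t)$ be the supremum of $\limsup_N\Es R(X_0,X_t)$ over all sequences $(m,n)$, and define $\widehat q(t)$ likewise. Denote their limits as $t\to\infty$ by $q$ and $\widehat q$. We claim that
\begin{equation}\label{fixed}
q\le\phi(\widehat q\,),\qquad\widehat q\le\alpha\,\cI(q).
\end{equation}

The functions $x_n$ and $\eta(S_m)$ are odd, so they have $\mu$-mean zero. By exchangeability,
\[
\Es R(X_0,X_t)\le\Es\cV_t(x_n),\qquad\Es\hR(X_0,X_t)\le\alpha\,\Es\cV_t(\eta(S_m)).
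\]
Apply Lemma \ref{lem-cav} with $s=T$, removing one spin in the first case and one row in the second. As $(a,b)\mapsto a^2/b$ is convex, the leading term in \eqref{cav} is at most the average, over an exponential time $\tau$ of mean $T$, of
\begin{equation}\label{local}
\Es'\E_g\big[\nu(F)^2/\nu(W)\big],\qquad\nu=P'_\tau(X'_0,\cdot).
\end{equation}
Fix $\tau$. Two independent samples from $\nu$ have the joint law of $(X'_0,X'_{2\tau})$. By Lemma \ref{lem-self}, along subsequences their overlaps $R$ and $\hR$ converge in probability to constants $r\le q(2\tau)$ and $\widehat r\le\widehat q(2\tau)$.

For the spin cavity, put $\zeta_a=\nu(\eta_1(S_a))$ and $w^*(\sigma)=\prod_a(1+\sigma g_{an}\zeta_a/\sqrt N)$. Computing as in \eqref{kern}, the second moments under $\E_g$ of $\nu(w(\cdot,\sigma))$ and of $w^*(\sigma)$, as well as their mixed moment, all tend to $e^{\widehat r}$. So their difference vanishes in $L^2$. By the central limit theorem, $w^*(\sigma)$ converges in law to $\exp(\sigma\sqrt{\widehat r}\,\xi-\widehat r/2)$, jointly for $\sigma=\pm1$. The function $a^2/b$ is Lipschitz on $\{|a|\le b\}$, so \eqref{local} tends to
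\[
e^{-\widehat r/2}\,\E\big[\sinh^2(\sqrt{\widehat r}\,\xi)/\cosh(\sqrt{\widehat r}\,\xi)\big]=\phi(\widehat r).
\]

For the row cavity, $W=\psi(S_m)+o(1)$ and $F=\psi'(S_m)+o(1)$. Let $\bar y$ be the barycentre of $\nu$. The same second moment computation, now by Lindeberg's method, shows that $\nu(W)-\Psi_r(S_m(\bar y))$ and $\nu(F)-\Psi'_r(S_m(\bar y))$ vanish in $L^2$. Since $S_m(\bar y)$ converges in law to $\sqrt r\,\xi$, the limit of \eqref{local} is $\cI(r)$.

The quantity \eqref{local} is bounded uniformly in $\tau$. Letting $N\to\infty$, then $t\to\infty$ and then $T\to\infty$ proves \eqref{fixed}. As $\alpha<\ad$, it follows that $q=0$, and hence $\widehat q=0$.

Choose $T_0$ with $q(T_0),\widehat q(T_0)<\ep/8$. By monotonicity and Lemma \ref{lem-self}, for $t\ge T_0$ and even $l$, the $l$-th moments of both overlaps are at most $(\ep/4)^l+C^l\delta_N$, with $\delta_N$ negligible. Markov's inequality with $l=2\lceil D\log N\rceil$, for arbitrary $D$, completes the proof. \qed

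\section{Proof of Proposition \ref{prop-micro}}\label{sec-micro}

Fix an even $K>4D$. By Remark \ref{rem-KS} we can fix $\delta>0$ with $\gamma:=(1+\delta)^2\alpha\lambda^2<1$. A small $\ep>0$ will be chosen last. The constants $C$ and $\La$ may depend on $K$ and $\delta$, but not on $\ep$. For $t\ge1$, we write $\err$ for any bound of the form $C_\ep(t^{-1/2}+N^{-K/4})$. Put
\[
a_l(t,n)=\max_{m\le M}\Es\cV_t(x_1\cdots x_l)\le1,\qquad\|a(t,n)\|=\sum_{l=1}^Ka_l(t,n),
\]
with $a_0=0$. We shall obtain a nearly triangular linear recursion for $a_1,\dots,a_K$.

\subsection{High degrees}
We claim that
\begin{equation}\label{tail}
a_l(t,n)\le C\ep\|a(t,n)\|+\err,\qquad K<l\le N^{1/4}.
\end{equation}
Let $e_l(x,y)$ be the average of $x_By_B$ over $|B|=l$, so that $e_1=NR/n$. By exchangeability, with $\tau$ exponential of mean $t$,
\[
\Es\cV_t(x_1\cdots x_l)=\Es e_l(X_0,X_\tau)-\Es e_l(X_0,X_\infty),
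\]
and the last expectation is non-negative. The recurrence $(n-l)e_{l+1}=ne_1e_l-le_{l-1}$ gives, by induction, $|e_l|\le(2|e_1|+N^{-1/4})^l$ for $l\le N^{1/4}$. By Proposition \ref{prop-macro}, $|R(X_0,X_\tau)|\le\ep$ except with probability $\err$. So for $l>K$,
\[
\Es e_l(X_0,X_\tau)\le C\ep\,\Es e_1(X_0,X_\tau)^K+\err .
\]
Now $e_1^K$ is a convex combination of $e_0,\dots,e_K$. Therefore $\Es e_1(X_0,X_\tau)^K\le\|a(t,n)\|+\Es e_1(X_0,X_\infty)^K$. The last term is $O(N^{-K/2})$ by Propositions \ref{prop-macro} and \ref{prop-static}(a), and \eqref{tail} follows.

\subsection{The linearized cavity inequality}
When removing $k\le K$ spins we take $h=\sigma_A$. When removing $j$ rows we take $h=\prod_a\eta_{l_a}(S_a)$, with the product over these rows and $1\le l_a\le K$. Call $h$ \emph{basic} if $h=\sigma_A$, or if all $l_a=1$.

Let $F^0=\E_\sigma[hw]$, so that $F=F^0-\mu(h)W$. Expand $F^0$ and $W$ in Fourier series in the removed entries $g$. Let $W_{\le}$ and $W_{>}$ be the parts of $W$ of degree at most $K$ and above $K$. Split $F^0=F_1+F_2$, where $F_1$ is any partial sum of terms of degree at most $K$. With $s=\ep t$, set $Q(\cdot)=\Es'\E_g\cV'_s(\cdot)$. By Parseval's identity, $Q$ is additive over Fourier terms.

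\begin{lem}\label{lem-lin}
With $\omega=\ep$ if $h$ is basic, and $\omega=1$ otherwise,
\[
\Es\cV_t(h)\le(1+\delta+\La\ep)\,Q(F_1)+\La\big[Q(F_2)+\omega\,Q(W_\le)+Q(W_>)+\err\big].
\]
\end{lem}

\begin{proof}
By \eqref{kern} for spins, and by Lindeberg's method for rows,
\[
|\E_g[W(x)W(y)]-1|\le\La\big(|R(x,y)|+|\hR(x,y)|+o(1)\big).
\]
For basic $h$ the same bound holds for $|\E_g[F^0(x)F^0(y)]|$. Indeed, this kernel is $\sinh^k\hR+o(1)$ for spins, and for rows it is a product of kernels of odd functions.

Apply Proposition \ref{prop-macro} with $\ep^2$ in place of $\ep$, and take $T=\max(1,T_0)/\ep^2$. Let $\bar W=\Pi'_TW$, and recall that $\mu(h)=\mu'(F^0)/Z$ with $Z\ge1/\La$. Outside a set of pairs $(\mu',x)$ of negligible probability under $\Ps'$, with $x\sim\mu'$, we get
\begin{equation}\label{small}
\E_g(\bar W(x)-1)^2\le\La\ep^2,\qquad\text{and, for basic $h$,}\qquad\E_g\,\mu(h)^4\le\La\ep^2 .
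\end{equation}
The exceptional set contributes at most $\La\,\err$ below, because $\E_gw^2\le\La$ pointwise.

Let $U_1,U_2,U_W$ be the images under $\Pi'_s$ of $F_1,F_2,W$, each centred under $\mu'$. The squared $L^2(\mu')$ norm of each is at most $\cV'_s$ of the corresponding function. As $\Pi'_sF=U_1+U_2-\mu(h)U_W$ and $\bar W\ge1/\La$,
\[
\frac{(\Pi'_sF)^2}{\bar W}\le(1+\delta)U_1^2+\La U_1^2|\bar W-1|+\La U_2^2+\La\,\mu(h)^2U_W^2 .
\]
Bonami's inequality \cite{OD} states that $(\E_g|P|^4)^{1/2}\le3^K\E_g|P|^2$ for polynomials $P$ of degree at most $K$. By Minkowski's inequality, it extends to polynomials with values in a Hilbert space. Together with Cauchy--Schwarz and \eqref{small}, it gives
\[
\E_g\big[U_1(x)^2|\bar W(x)-1|\big]\le\La\ep\,\E_gU_1(x)^2,\qquad
\E_g\big[\mu(h)^2\cV'_s(W_\le)\big]\le\La\omega\,\E_g\cV'_s(W_\le).
\]
For $W_>$ we simply use $|\mu(h)|\le\La$. The same estimates control the term $\La\ep\cV'_s(F)$, so the claim follows from Lemma \ref{lem-cav}.
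\end{proof}

\subsection{Removing rows}
Abbreviate $a_l=a_l(\ep t,n)$ and $\|a\|=\|a(\ep t,n)\|$. For $h$ a product over $j\ge1$ rows, we claim that
\begin{align}
\Es\cV_t(h)&\le C^j\big(\|a\|+\err\big)&&\text{in general},\label{R1}\\
\Es\cV_t(h)&\le C^j\Big(\sum_{j\le l\le K}a_l+\ep\|a\|+\err\Big)&&\text{for basic }h,\label{R2}\\
\Es\cV_t(h)&\le(1+\delta)\lambda^{2j}a_j+C\Big(\sum_{j<l\le K}a_l+\ep\|a\|+\err\Big)&&\text{for basic $h$ and }j\le K.\label{R3}
\end{align}

Both $F^0$ and $W$ have the form $\prod_a\varphi_a(S_a)$. By \eqref{fourier}, their Fourier terms are indexed by tuples $(B_a)$ of subsets of $[n]$. Each tuple contributes to $Q$ at most its weight $\prod_a\widehat\varphi_a(B_a)^2$ times $a_l$, where $l$ is the size of the symmetric difference of the $B_a$.

The total weight is at most $C^j$. By \eqref{fourier} and symmetry, the tuples that are not pairwise disjoint have weight at most $C^j/N$. Those with $\sum|B_a|>N^{1/4}$ have weight at most $C^jN^{-K/4}$. In view of \eqref{tail}, it follows that
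\[
Q(F^0)+Q(W_\le)\le C^j(\|a\|+\err),\qquad Q(W_>)\le C^j(\ep\|a\|+\err).
\]
Lemma \ref{lem-lin} with $F_1=0$ now gives \eqref{R1}. For basic $h$, the factors of $F^0$ are odd, so all $B_a$ are non-empty. Disjoint tuples then have $l\ge j$, which gives \eqref{R2}.

For \eqref{R3}, let $F_1$ consist of the tuples of singletons. The disjoint tuples in $F_2$ have $l>j$. Each factor $\varphi_a$ converges to $\psi'$, together with its derivative, so $n\,\widehat\varphi_a(\{1\})^2\to\lambda^2$. Hence $Q(F_1)\le\lambda^{2j}a_j+\ep\|a\|$, and \eqref{R3} follows.

\subsection{Removing spins}
Fix $1\le k\le K$ and take $h=\sigma_A$ with $|A|=k$. By \eqref{wspin}, the Fourier terms of $F^0$ are indexed by families $(B_a)_{a\le m}$ of subsets of $A$ whose symmetric difference is $A$. Those of $W$ are indexed by families whose symmetric difference is empty. Each family contributes to $Q$ the amount
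\[
N^{-\sum_a|B_a|}\ \Es'\cV'_s\Big(\prod_a\eta_{|B_a|}(S_a)\Big).
\]
The families with exactly $j$ non-empty sets have total weight at most $C^j/j!$. Among these, the families containing a set of size two or more have weight at most $C^j/(j!N)$, and we bound their contribution by \eqref{R1}. The remaining families consist of singletons, so that their products are basic. They have $j\ge k$ in $F^0$ and $j>K$ in $W_>$.

Let $F_1$ consist of the families of exactly $k$ singletons. Their total weight is at most $(m/N)^k\le\alpha^k$. Apply \eqref{R3} to $F_1$, apply \eqref{R2} to the singleton families in $F_2$ and $W_>$, and apply \eqref{R1} to $W_\le$. All sums over $j$ converge, and Lemma \ref{lem-lin} yields
\begin{equation}\label{rec}
a_k(t,n)\le\gamma\,a_k(\ep^2t,n-k)+C\sum_{k<l\le K}a_l(\ep^2t,n-k)+C\ep\|a(\ep^2t,n-k)\|+\err .
\end{equation}

\subsection{Iterating the recursion}
For $r\le\sqrt N$ let
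\[
\mathcal N(t,r)=\max\{b^ka_k(t,n):\ 1\le k\le K,\ n\ge N-r\}.
\]
With $C$ as in \eqref{rec}, choose $b>1$ so that $C/(b-1)\le(1-\gamma)/3$. Then choose $\ep$ so that $C\ep Kb^K\le(1-\gamma)/3$. For $\gamma'=(2+\gamma)/3<1$, the recursion \eqref{rec} becomes
\[
\mathcal N(t,r)\le\gamma'\,\mathcal N(\ep^2t,r+K)+C_\ep(t^{-1/2}+N^{-K/4}).
\]
Let $t$ be a power of $N$, and iterate $\lfloor\log t/(4\log(1/\ep))\rfloor$ times starting from $r=0$. The time stays above $\sqrt t$, and $r$ stays $O(\log N)$. As $\mathcal N\le b^K$, we arrive at
\[
\mathcal N(t,0)\le C_\ep(t^{-c}+N^{-K/4})
\]
for some $c>0$ that does not depend on $t$. By \eqref{tail}, a bound of the same form holds for $a_l(t,N)$ whenever $l\le N^{1/4}$. Since $K>4D$, taking $t$ to be a large enough power of $N$ proves Proposition \ref{prop-micro}. \qed

\end{document}
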